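\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\title{Rigidity of Anosov subgroups of $\operatorname{PO}(2k,\mathbb{C})$\\ and compact quotients of complex spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\bs}{\backslash}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\PO}{\operatorname{PO}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PSO}{\operatorname{PSO}}
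\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Gt}{\operatorname{G}_2}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Leb}{\operatorname{Leb}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\begin{document}

\maketitle

\begin{abstract}
Let $k\geq 3$. We prove that a $P_1$-Anosov subgroup of $\PO(2k,\bC)$ has virtual cohomological dimension at most $2k-1$, and that equality holds only for the uniform lattices of the real form $\PO(2k-1,1)$. By triality, every compact quotient of the complex sphere $\OO(8,\bC)/\OO(7,\bC)$ is standard: up to finite cover, it comes from a uniform lattice of $\Spin(7,1)$. This completes the classification of compact quotients of complex spheres. It also shows that $\Spin(7,\bC)/\Gt(\bC)$ has no compact quotient.
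\end{abstract}

\section{Introduction}

Anosov subgroups, which originate in the work of Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, are word hyperbolic groups whose boundary embeds in a flag manifold as a set of pairwise transverse points. Transversality bounds the dimension of the boundary, hence the virtual cohomological dimension ($\vcd$) of the group. The groups attaining such a bound are of special interest. They include the groups dividing strictly convex sets \cite{CT} and the fundamental groups of many compact pseudo-Riemannian locally symmetric spaces \cite{KT}. They can be very flexible. For instance, in $\PO(p,2)$ they can be Zariski dense, and they need not be isomorphic to lattices \cite{MST}.

We show that this flexibility disappears for the complex orthogonal groups of even degree. Let $P_1$ be the stabilizer in $\PO(2k,\bC)$ of an isotropic line of $\bC^{2k}$.

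\begin{maintheo}
Let $k\geq 3$ and let $\Ga$ be a $P_1$-Anosov subgroup of $\PO(2k,\bC)$. Then $\vcd(\Ga)\leq 2k-1$, with equality if and only if $\Ga$ is conjugate to a uniform lattice of $\PO(2k-1,1)$.
\end{maintheo}

Nothing is assumed about the isomorphism type of $\Ga$ or the regularity of its limit set. The condition $k\geq3$ is needed: a uniform lattice of $\SO(3,\bC)$ is $P_1$-Anosov in $\PO(4,\bC)$ and has $\vcd$ equal to $3$, but it fixes a line and so is not a lattice in a conjugate of $\PO(3,1)$.

\paragraph{Compact quotients of complex spheres.}
The \emph{complex sphere}
\[\bS^\ell_\bC=\{z\in\bC^{\ell+1}: z_1^2+\dots+z_{\ell+1}^2=1\}\simeq\OO(\ell+1,\bC)/\OO(\ell,\bC)\]
is the model of holomorphic Riemannian geometry of nonzero constant curvature. A \emph{compact quotient} of a reductive homogeneous space $G/H$ is its quotient by a discrete subgroup of $G$ acting properly discontinuously and cocompactly. It is \emph{standard} if this subgroup is virtually a uniform lattice in a reductive subgroup of $G$ acting properly on $G/H$. The basic problems are to decide whether compact quotients exist, whether they are rigid, and what their topology is \cite[Questions~1.1--1.3]{KT}.

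For complex spheres the first problem is solved: by Kassel, Morita and Tholozan \cite[Th.~1.8]{KMT}, compact quotients exist exactly for $\ell\in\{1,3,7\}$. The case $\ell=1$ is elementary. For $\ell=3$ the sphere is $\SL(2,\bC)$. Nonstandard quotients were found by Ghys \cite{Ghy} and Kobayashi \cite{Kob}, and Gu\'eritaud and Kassel \cite{GK} described all of them in terms of contracting equivariant maps of $\mathbf H^3$.

For $\ell=7$, Kobayashi and Yoshino \cite[Th.~4.2.1]{KY} found that $\Spin(7,1)$, embedded in $\SO(8,\bC)$ by a half-spin representation, acts transitively on $\bS^7_\bC$ with compact stabilizers. The resulting standard quotients are locally rigid by the Calabi--Weil theorem (see \cite{KK} for a general study of deformations of standard quotients). Local rigidity does not exclude exotic quotients, such as those of \cite{MST} for $\SO(2p,2)/\operatorname{U}(p,1)$. To our knowledge, it was open whether $\bS^7_\bC$ has any. We prove that it has none.

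\begin{coro}\label{coro S7}
Every compact quotient of $\bS^7_\bC$ is standard. More precisely, a discrete subgroup of $\OO(8,\bC)$ acting properly discontinuously and cocompactly on $\bS^7_\bC$ is virtually a uniform lattice in a half-spin copy of $\Spin(7,1)$.
\end{coro}

Together with \cite{KMT}, this describes all compact quotients of $\bS^\ell_\bC$ for $\ell\geq4$. They occur only for $\ell=7$, and up to finite cover they are homogeneous bundles over closed real hyperbolic $7$-manifolds.

The sphere $\bS^7_\bC$ is also homogeneous under $\Spin(7,\bC)$, with stabilizer $\Gt(\bC)$. This gives a new space without compact quotients.

\begin{coro}\label{coro G2}
The homogeneous space $\Spin(7,\bC)/\Gt(\bC)$ has no compact quotient.
\end{coro}

\paragraph{Empty domains of discontinuity.}
Let $\Ga<\PO(2k,\bC)$ be $P_1$-Anosov. By \cite{GW}, it acts properly and cocompactly on the set $\Omega_\Ga$ of maximal isotropic subspaces of $\bC^{2k}$ which contain no line of its limit set. We determine when this set is empty.

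\begin{coro}\label{coro dod}
For $k\geq3$, the set $\Omega_\Ga$ is empty if and only if $\Ga$ is conjugate to a uniform lattice of $\PO(2k-1,1)$.
\end{coro}

For $k=3$, the Main Theorem says that a $P_2$-Anosov subgroup of $\SL(4,\bC)$ with $\vcd$ equal to $5$ is virtually a lattice in a conjugate of $\SL(2,\mathbb H)$. This classifies the complex linear groups in the exceptional case $\operatorname{Gr}_4(\bR^8)$ of the dimension bound of Canary--Tsouvalas \cite{CT}.

Our argument uses both the complex structure and the parity of the degree. It does not decide the analogous questions for $\PO(2k+1,\bC)$ or for the real pseudo-Riemannian hyperbolic spaces.

\paragraph{Outline of the proof of the Main Theorem.}
Our first step resembles an idea of Li \cite{Li}, who proved that $\{P_1,P_q\}$-Anosov subgroups of $\PO(p,q)$ have $\vcd$ less than $p$ when $p>q\geq2$. Li observes that secants of the limit set automatically avoid the isotropic subspaces given by the second Anosov condition. By the hyperconvexity theory of \cite{PSW1,ZZ}, the limit set is then a $\mathcal C^1$ graph with isotropic tangent directions, and these directions lead to a topological contradiction.

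We have no second Anosov condition, but by transversality a similar observation applies to all maximal isotropic subspaces at once. In an affine chart $\bC^n$, with $n=2k-2$, the limit set is a graph over $\bC^n/I$ for every such subspace $I$. The areas of these projections give a dichotomy. Either the graph is pointwise Lipschitz on a set of positive measure, or its small pieces flatten along isotropic directions so much that their holomorphic volumes are summable. We exclude the second alternative by showing that a holomorphic $n$-form has a nonzero period on the limit set, by Borsuk's theorem. In the first alternative there is a point of differentiability, and zooming in at this point shows that the limit set is a real sphere.

Several ingredients have precedents. Counting shadows with singular values appears in \cite{PSW2}. Bounding the size of a rough cycle from below by a closed form goes back to Gromov \cite{Gro}, and the summability argument is in the spirit of the $\ell^p$-cohomology of \cite{BP}. Zooming in to recognize a round sphere is familiar in rank one \cite{BK,Kap}.

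\paragraph{Organization of the paper.}
Section~\ref{Pre} fixes the notation and proves that the limit set is a self-similar graph. Section~\ref{Rig} computes the period, establishes the dichotomy, and proves the Main Theorem and its corollaries.

\section{Preliminaries and preparatory results}\label{Pre}

We fix $k\geq3$ and put $G=\PO(2k,\bC)$ and $n=2k-2$. Thus $n$ is even and $n\geq4$.

\subsection{The complex quadric}

On $\bC^n$, let $\langle w,w'\rangle=\sum w_jw_j'$ and $q(w)=\langle w,w\rangle$, and let $|\cdot|$ be the Hermitian norm. Endow $\bC^{2k}=\bC\oplus\bC^n\oplus\bC$ with the bilinear form
\[b\big((a,w,c),(a',w',c')\big)=2\langle w,w'\rangle-ac'-a'c\ .\]
Let $Q=G/P_1$ be the quadric of isotropic lines. Two points of $Q$ are \emph{transverse} if they are not $b$-orthogonal. The points transverse to $\infty:=[0:0:1]$ are identified with $\bC^n$ by $w\mapsto[1:w:q(w)]$. Two points $w,w'$ of this chart are transverse if and only if $q(w-w')\neq0$. We set
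\[d(w,w'):=|q(w-w')|^{1/2}\ .\]

The stabilizer $P_1$ of $\infty$ is the group of \emph{similarities}
\[p(w)=z+\lambda gw\ ,\qquad z\in\bC^n,\quad\lambda\in\bC^*,\quad g\in\OO(n,\bC)\ .\]
We call $|\lambda|$ the \emph{ratio} of $p$ and the operator norm $\|g\|\geq1$ its \emph{distortion}. A similarity multiplies $d$ by its ratio. The group $G$ also contains the inversion $\iota(w)=w/q(w)$. It acts transitively on triples of pairwise transverse points, one of which is $(0,e,\infty)$, where $e=(1,0,\dots,0)$.

The real points of $Q$ form the sphere $\bR^n\cup\{\infty\}$. This sphere contains a projective frame, so an element of $G$ preserving it is represented by a real matrix. Hence its stabilizer is $\PO(n+1,1)=\PO(2k-1,1)$.

Let $I\subset\bC^n$ be a maximal isotropic subspace. It has real dimension $n$, and its Hermitian orthogonal complement is the isotropic subspace $\bar I$. Let $\pi_I:\bC^n\to\bar I$ be the projection along $I$. Since $q(w)=2\langle w-\pi_Iw,\pi_Iw\rangle$, we have
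\begin{equation}\label{eq proj}
|q(w)|\leq2\,|w|\,|\pi_Iw|\ .
\end{equation}
For $g\in\OO(n,\bC)$, let $J(g,I)$ be the factor by which $g$ multiplies the Hermitian norm of a Pl\"ucker vector of $I$.

\begin{lem}\label{lem jac}
There are maximal isotropic subspaces $I_1,\dots,I_s$ and $c_0>0$ such that
\[\sum_{a=1}^sJ(g^{-1},I_a)^2\geq c_0\|g\|^2\qquad\text{for all }g\in\OO(n,\bC)\ .\]
\end{lem}

\begin{proof}
Write $g^{-1}=u\exp(iS)$ with $u\in\OO(n,\bR)$ and $S$ real antisymmetric. The positive eigenspaces of $iS$, together with a maximal isotropic subspace of its kernel, span a maximal isotropic subspace $I$. On $I$ the eigenvalues of $\exp(iS)$ are at least $1$, and the largest is $\|g^{-1}\|=\|g\|$. So $J(g^{-1},I)\geq\|g\|$. Now choose the $I_a$ so that their Pl\"ucker vectors span the same linear space as those of all maximal isotropic subspaces. Then $\sup_IJ(g^{-1},I)$ is at most a fixed multiple of $\max_aJ(g^{-1},I_a)$.
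\end{proof}

\subsection{Anosov subgroups and compact quotients}

A subgroup $\Ga<G$ is \emph{$P_1$-Anosov} if it is finitely generated and the ratio of the two largest singular values of $\ga\in\Ga$ grows exponentially with the word length of $\ga$. This is equivalent to the original definition by \cite{KLP,BPS}. We only use the following consequence \cite{GW}: $\Ga$ is discrete and word hyperbolic, and its boundary is equivariantly homeomorphic to a compact set $\La\subset Q$ of pairwise transverse points, the \emph{limit set}.

We identify $\La$ with the boundary and assume that $\Ga$ is not virtually cyclic. The action on $\La$ is minimal, and it is properly discontinuous and cocompact on triples of distinct points \cite{Bow}. If $\ga_j\to x$ and $\ga_j^{-1}\to y$ in $\Ga\cup\La$, then $\ga_j$ converges to $x$ uniformly on compact subsets of $\La\setminus\{y\}$.

\begin{theo}[Bestvina--Mess \cite{BM}]\label{theo BM}
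Let $\Ga$ be a torsion-free word hyperbolic group with boundary $\La$, and let $\cR$ be a Rips complex of $\Ga$ with large parameter. Then $\bar\cR=\cR\cup\La$ is a compact absolute retract, and $\operatorname{cd}(\Ga)=\dim\La+1$. If $\La$ is an $n$-sphere, then $\Ga$ is a Poincar\'e duality group of dimension $n+1$, whose orientation character is given by the action on $H_n(\La)$.
\end{theo}

The link with complex spheres is the following special case of a result of Kassel and Tholozan. We label the simple roots of $\SO(8,\bC)$ so that $\alpha_1$ corresponds to $P_1$ and $\alpha_2$ is the central node.

\begin{theo}[{\cite[Prop.~1.13 and Table~2, case III$_1$]{KT}}]\label{theo KT}
Let $\Ga<\SO(8,\bC)$ be a discrete subgroup acting properly discontinuously and cocompactly on $\SO(8,\bC)/\SO(7,\bC)$. Then $\Ga$ is word hyperbolic, its boundary has dimension $6$, and it is Anosov with respect to $\alpha_3$ or $\alpha_4$.
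\end{theo}

\subsection{The limit set is a graph}

Let $\Ga<G$ be $P_1$-Anosov, with limit set $\La$.

\begin{defn}
A \emph{model} of $\La$ is a set $E=g\La\setminus\{\infty\}$, where $g\in G$ and $\infty\in g\La$.
\end{defn}

By transversality, a model is a closed subset of $\bC^n$ none of whose secants is isotropic.

\begin{lem}\label{lem graph}
For every model $E$ and every maximal isotropic subspace $I$, the map $\pi_I:E\to\bar I$ is injective and proper. In particular $\dim\La\leq n$. Equality holds if and only if $\pi_I:E\to\bar I$ is a homeomorphism, and then $\La$ is an $n$-sphere.
\end{lem}

\begin{proof}
Injectivity holds because no secant lies in $I$. If $w$ leaves every compact subset of $E$, then $[1:w:q(w)]\to[0:0:1]$. Hence $|q(w)|/|w|\to\infty$, and $|\pi_Iw|\to\infty$ by \eqref{eq proj}. So $\La$ embeds in the one-point compactification of $\bar I\simeq\bR^n$.

Suppose $\dim\La=n$. Then $\pi_I(E)$ has nonempty interior, so some open subset of $\La$ is an $n$-manifold. By minimality, $\La$ is an $n$-manifold. By invariance of domain $\pi_I(E)$ is open, and since it is closed it equals $\bar I$. The converse is clear.
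\end{proof}

\subsection{Self-similarity}\label{sec self}

From now on, until the proof of the Main Theorem, we assume $\dim\La=n$. Passing to a subgroup of finite index does not change $\La$. So, by Selberg's lemma, we may assume that $\Ga$ is torsion-free and preserves the orientation of $\La$.

Fix a compact set $\cT$ of triples of distinct points of $\La$ which meets every $\Ga$-orbit of triples, and in which every point of $\La$ occurs as a third entry. Fix a compact set $C\subset G$ such that
\[\cT=\{c^{-1}(0,e,\infty):c\in C\}\ .\]
The models $F_c=c\La\setminus\{\infty\}$, for $c\in C$, are called \emph{normalized}. They contain $0$ and $e$.

\begin{lem}\label{lem rescale}
There is a constant $A\geq1$ with the following properties.
\begin{itemize}
\item[(1)] Every point $w$ of a normalized model satisfies $|w|\leq A\max(1,|q(w)|)$.
\item[(2)] Let $E=g\La\setminus\{\infty\}$ be a model, $z\in E$ and $r>0$. There are $\ga\in\Ga$ and $c\in C$ such that $p=g\ga c^{-1}$ is a similarity of ratio $r$, with $p(0)=z$ and $p(F_c)=E$.
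\item[(3)] In every model, $d(z',z'')\leq2A\max\big(d(z,z'),d(z,z'')\big)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Every point of $c\La$ is transverse to $0$ or to $\infty$. Therefore the function $[a:w:a']\mapsto\max(|a|,|a'|)/|(a,w,a')|$ is positive on the compact set $C\La$. Apply its lower bound to $[1:w:q(w)]$.

(2) The set $E$ is connected and $d(z,\cdot)$ is unbounded on it. So there is $z'\in E$ with $d(z,z')=r$. Write $g^{-1}(z,z',\infty)=\ga c^{-1}(0,e,\infty)$. Then $p=g\ga c^{-1}$ has the required properties.

(3) Apply (2) with $r=\max(d(z,z'),d(z,z''))$. By (1), the points $p^{-1}z'$ and $p^{-1}z''$ have norm at most $A$, and $d(w,w')\leq|w-w'|$ for all $w,w'$.
\end{proof}

Thus $d$ is a quasi-metric on every model $E$. We write $B_E(z,r)$ and $\bar B_E(z,r)$ for its open and closed balls. By (1) and (2), closed balls are compact. It follows that the balls centered at $z$ form a neighborhood basis of $z$ in $E$.

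For every $E$, $z$ and $r$, we fix a similarity as in (2) and denote its distortion by $\kappa(z,r)$. We say that $z\in E$ has \emph{bounded distortion} if $\sup_{r\leq1}\kappa(z,r)<\infty$. Let $\cB(E)$ be the set of these points. Finally, Lemmas~\ref{lem jac} and~\ref{lem graph} allow us to define a Radon measure on $E$ by
\[\nu(X):=\sum_{a=1}^s\Leb\big(\pi_{I_a}(X)\big)\ .\]

\begin{lem}\label{lem area}
There is $c_1>0$ such that $\nu(B_E(z,r))\geq c_1\,r^n\,\kappa(z,r)^2$ for all $E$, $z$ and $r$.
\end{lem}

\begin{proof}
Let $p(w)=z+\lambda gw$ be the chosen similarity and $F=p^{-1}(E)$. Let $I$ be maximal isotropic and $I'=g^{-1}I$. If $w\in F$ and $|q(w)|\geq1$, then $|\pi_{I'}w|\geq1/(2A)$ by \eqref{eq proj} and Lemma~\ref{lem rescale}(1). As $\pi_{I'}$ maps $F$ onto $\overline{I'}$, the set $\pi_{I'}(B_F(0,1))$ contains the open Euclidean ball of radius $1/(2A)$.

The map $p$ induces an affine map $\bC^n/I'\to\bC^n/I$. Since $|\det g|=1$, its real Jacobian is $r^nJ(g,I')^{-2}=r^nJ(g^{-1},I)^2$. It sends $\pi_{I'}(B_F(0,1))$ to $\pi_I(B_E(z,r))$. Sum over $I=I_1,\dots,I_s$ and use Lemma~\ref{lem jac}.
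\end{proof}

\section{Rigidity in the maximal dimension}\label{Rig}

We keep the assumptions of Section~\ref{sec self}. The heart of the proof is the following statement, which plays the part of the $\mathcal C^1$-regularity in \cite{Li}.

\begin{prop}\label{prop key}
For some normalized model $F$, the set $\cB(F)$ has positive outer measure for $\nu$.
\end{prop}

We prove it by showing that a certain series diverges, and that it would converge if the proposition failed.

\subsection{A holomorphic period}\label{sec period}

Choose a nontrivial element $\ga_0\in\Ga$. After a conjugation, which only translates the set $C$ and leaves the normalized models unchanged, its attracting and repelling points in $\La$ are $0$ and $\infty$. In this subsection and the next, $E:=\La\setminus\{\infty\}$. We have $\ga_0(w)=\lambda gw$ with $g\in\OO(n,\bC)$, and $|\lambda|<1$ because $\ga_0^je'\to0$ for every $e'\in E$. Replacing $\ga_0$ by its square, we assume $\det g=1$.

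On $D:=\{w\in\bC^n:q(w)\neq0\}$, consider the closed form
\[\theta:=\frac{dw_1\wedge\dots\wedge dw_n}{q(w)^{n/2}}\ .\]
It is invariant under $\ga_0$, so it descends to $\langle\ga_0\rangle\bs D$. This manifold contains
\[\Sigma:=\langle\ga_0\rangle\bs(E\setminus\{0\})\ ,\]
which is a closed oriented topological $n$-manifold.

\begin{lem}\label{lem period}
The class of $\theta$ has a nonzero value on the fundamental class $[\Sigma]$.
\end{lem}

\begin{proof}
Let $E^{(2)}$ be the space of pairs of distinct points of $E$. It is homotopy equivalent to $\bS^{n-1}$, hence simply connected. So $q(z-z')$ has a continuous logarithm $L(z,z')$ on $E^{(2)}$. The function $L(z,z')-L(z',z)$ is constant and antisymmetric, so it vanishes. Therefore
\[U:E^{(2)}\to\bS^{n-1}_\bC\ ,\qquad U(z,z')=e^{-L(z,z')/2}(z-z')\ ,\]
satisfies $U(z',z)=-U(z,z')$.

Let $\varphi:\bR^n\to E$ be a homeomorphism with $\varphi(0)=0$. The map $v\mapsto U(\varphi(v),\varphi(-v))$ from $\bS^{n-1}$ to $\bS^{n-1}_\bC$ is odd. So is the homotopy equivalence $\bS^{n-1}_\bC\to\bS^{n-1}$ given by $x+iy\mapsto x/|x|$. By Borsuk's theorem, their composition has odd degree. Using the homotopy $U(\varphi(v),\varphi(-sv))$, $s\in[0,1]$, we find that the map
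\[u:E\setminus\{0\}\to\bS^{n-1}_\bC\ ,\qquad u(z)=U(z,0)\ ,\]
has odd degree on $H_{n-1}$.

The covering $\bC\times\bS^{n-1}_\bC\to D$, $(t,u)\mapsto e^tu$, pulls $\theta$ back to $dt\wedge\eta$. Here $\eta$ is the $\SO(n,\bC)$-invariant holomorphic volume form which restricts to the volume form of the real sphere. The map $z\mapsto(L(z,0)/2,u(z))$ lifts the inclusion of $E\setminus\{0\}$. It intertwines $\ga_0$ with a map $(t,u)\mapsto(t+\tau,\pm gu)$, where $\operatorname{Re}\tau=\log|\lambda|\neq0$ and $\pm g\in\SO(n,\bC)$.

Hence $dt$ and $\eta$ define cohomology classes on $\Sigma$. The first is $\tau\alpha$, where $\alpha\in H^1(\Sigma;\bZ)$ classifies the covering $E\setminus\{0\}\to\Sigma$. The Poincar\'e dual of $\alpha$ is the image of a generator of $H_{n-1}(E\setminus\{0\})$. So
\[\langle[\theta],[\Sigma]\rangle=\pm\,\tau\,\deg(u)\operatorname{vol}(\bS^{n-1})\neq0\ .\qedhere\]
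\end{proof}

We now compute this period on cycles that approximate $\Sigma$. For every $y\in\La$, choose $c(y)\in C$ which sends $y$ to $\infty$. For $\ga\in\Ga$, put
\[c_\ga:=c(\ga^{-1}\infty)\ ,\qquad p_\ga:=\ga c_\ga^{-1}\in P_1\ ,\qquad z_\ga:=p_\ga(0)\ ,\qquad z'_\ga:=p_\ga(e)\ .\]
The points $z_\ga,z_\ga'$ lie in $E$, and the ratio of $p_\ga$ is $r_\ga:=d(z_\ga,z_\ga')$. Note that $p_{\ga_0\ga}=\ga_0p_\ga$.

If $\ga_j\to z\in E$, then
\begin{equation}\label{eq conv}
z_{\ga_j}\to z\ ,\qquad z'_{\ga_j}\to z\ ,\qquad r_{\ga_j}\to0\ .
\end{equation}
Indeed, along a subsequence $\ga_j^{-1}$ tends to some $y\in\La$, and then $\ga_j^{-1}\infty\to y$ because $z\neq\infty$. The triples $c_{\ga_j}^{-1}(0,e,\infty)$ lie in $\cT$ and their third entries tend to $y$. So their first two entries stay in a compact subset of $\La\setminus\{y\}$, on which $\ga_j\to z$ uniformly.

\begin{lem}\label{lem div}
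There is $R>0$ such that the series
\begin{equation}\label{eq series}
\sum\big\{r_\ga^{\,n}\ :\ \ga\in\Ga,\ z_\ga\in\bar B_E(0,R),\ r_\ga\leq1\big\}
\end{equation}
diverges.
\end{lem}

\begin{proof}
Let $\cR$ be the Rips complex of Theorem~\ref{theo BM}. We use Borel--Moore homology. The fundamental class of $\Ga$ lifts to a $\Ga$-invariant, locally finite simplicial $(n+1)$-cycle $Z$ on $\cR$, whose image under the boundary isomorphism $H_{n+1}(\cR)\to H_n(\La)$ is $[\La]$. By invariance, $Z$ has bounded coefficients.

The space $Y:=\langle\ga_0\rangle\bs(\bar\cR\setminus\{0,\infty\})$ is compact. It is the union of $\Sigma$ and of the complex $\langle\ga_0\rangle\bs\cR$. The cycle $Z$ descends to this complex, and we keep its name. Its boundary in $H_n(\Sigma)$ is $[\Sigma]$, since the boundary map commutes with restriction to open sets and with pull-back by coverings.

Let $f:\cR\to\bC^n$ be the map which is affine on simplices and sends each vertex $\ga$ to $z_\ga$. It commutes with $\ga_0$. By \eqref{eq conv}, it extends continuously to $\cR\cup E$ by the identity of $E$. So $f^{-1}(D)$ is an invariant neighborhood of $E\setminus\{0\}$. Consequently there is a finite set $W_0$ of vertices of $\langle\ga_0\rangle\bs\cR$ such that every simplex with no vertex in $W_0$ is mapped into $\langle\ga_0\rangle\bs D$. Let $Y'\subset Y$ be the union of these simplices and of $\Sigma$. It is compact, and $f$ induces a map $Y'\to\langle\ga_0\rangle\bs D$ which is the inclusion on $\Sigma$.

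For a finite set of vertices $W\supset W_0$, let $Z_W$ be the part of $Z$ carried by the simplices having a vertex in $W$. The chain $Z-Z_W$ lies in $Y'$ and has boundary $-\partial Z_W$. So $\partial Z_W$ is a finite cycle with no vertex in $W$, and it is homologous to $\pm[\Sigma]$ in $Y'$. By Lemma~\ref{lem period},
\begin{equation}\label{eq const}
\Big|\int_{\partial Z_W}f^*\theta\Big|\quad\text{is a positive number independent of }W\ .
\end{equation}

Lift every simplex of $Y'$ to a fixed compact subset $X$ of the preimage of $Y'$ in $\bar\cR\setminus\{0,\infty\}$. Then $f(X)$ is compact in $D$, so $|q|$ is bounded below on it. Let $\sigma\subset X$ be an $n$-simplex and $\ga$ one of its vertices. The vertices of $\sigma$ have the form $\ga s$, with $s$ in a fixed finite set $S$. The similarities $p_\ga^{-1}p_{\ga s}=c_\ga sc_{\ga s}^{-1}$ belong to the compact set $P_1\cap CSC^{-1}$. Thus $f(\sigma)$ is the image under $p_\ga$ of an affine simplex of bounded Euclidean size. The complex determinant of the linear part of $p_\ga$ has modulus $r_\ga^{\,n}$, \emph{whatever its distortion}. Hence
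\[\Big|\int_\sigma f^*\theta\Big|\leq\mathrm{const}\cdot r_\ga^{\,n}\ .\]

The complex $\cR$ has bounded valence and $Z$ has bounded coefficients. If $\sum_{\ga\in\Ga\cap X}r_\ga^{\,n}$ were finite, the integral in \eqref{eq const} would therefore tend to $0$ as $W$ exhausts the vertices. So this sum is infinite. Finally, the points $z_\ga$ with $\ga\in\Ga\cap X$ lie in $f(X)$, hence in some ball $\bar B_E(0,R)$. By \eqref{eq conv}, all but finitely many of these $\ga$ satisfy $r_\ga\leq1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop key}}

Suppose that $\cB(F)$ is $\nu$-null for every normalized model $F$. We show that \eqref{eq series} converges for every $R$, which contradicts Lemma~\ref{lem div}.

\medskip\noindent\emph{Step 1: one economical cover.}
Fix a normalized model $F$ and $\varepsilon>0$. Let $O\supset\cB(F)$ be an open set with $\nu(O)<\varepsilon$. For each $z\in\bar B_F(0,2)$, choose $r\leq1$ such that either $B_F(z,r)\subset O$ or $\kappa(z,r)^2\geq1/\varepsilon$. All these balls lie in $\bar B_F(0,4A)$.

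The Vitali covering lemma holds in quasi-metric spaces. It gives a disjoint subfamily $B_F(z_i,r_i)$ whose dilates, by a factor depending only on $A$, cover $\bar B_F(0,2)$. By Lemma~\ref{lem area} and the inequality $\kappa\geq1$,
\[c_1\sum_ir_i^n\leq\nu(O)+\varepsilon\,\nu\big(\bar B_F(0,4A)\big)\ .\]
Taking $\varepsilon$ small and using compactness, we cover $\bar B_F(0,2)$ by finitely many open balls whose radii have $n$-th powers summing to at most $1/2$.

\medskip\noindent\emph{Step 2: uniformity.}
Let $F=F_c$, and let $c'\in C$ be close to $c$. The map $c'c^{-1}$ sends $c\La$ to $c'\La$, and it is uniformly close to the identity on a large Euclidean ball. By Lemma~\ref{lem rescale}(1), its inverse sends $\bar B_{F_{c'}}(0,1)$ into $\bar B_{F_c}(0,2)$. Moving the centers of the cover of Step~1 by $c'c^{-1}$, and keeping the radii, we thus obtain a cover of $\bar B_{F_{c'}}(0,1)$.

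As $C$ is compact, finitely many lists of radii suffice for all normalized models. With Lemma~\ref{lem rescale}(2), we obtain $\delta\in(0,1)$ with the following property. Every closed ball of radius $r$ in a model is covered by finitely many closed balls whose radii $r_i$ satisfy
\begin{equation}\label{eq subdiv}
r_i\geq\delta r\qquad\text{and}\qquad\sum_ir_i^n\leq\tfrac12r^n\ .
\end{equation}

\medskip\noindent\emph{Step 3: iteration.}
Let $0<\rho<R$. Starting from $\bar B_E(0,R)$, apply \eqref{eq subdiv} repeatedly to every ball of radius greater than $\rho$. The process stops at a cover by balls with radii in $(\delta\rho,\rho]$. Every ball is subdivided during the first $j$ rounds, as long as $\delta^{j-1}R>\rho$. So the sum of the $n$-th powers of the final radii is $O(\rho^\beta)$, where $\beta=\log2/\log(1/\delta)>0$. Hence $\bar B_E(0,R)$ is covered by $O(\rho^{\beta-n})$ closed balls of radius $\rho$.

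\medskip\noindent\emph{Step 4: counting.}
We claim that, for each ball $\bar B_E(z,\rho)$, the number of $\ga\in\Ga$ with $z_\ga\in\bar B_E(z,\rho)$ and $\rho/2<r_\ga\leq\rho$ is bounded independently of $z$ and $\rho$.

Let $p=\ga_1c^{-1}$ be the similarity of Lemma~\ref{lem rescale}(2) for $(z,\rho)$. For such a $\ga$, the points $w=p^{-1}z_\ga$ and $w'=p^{-1}z'_\ga$ of $F_c$ satisfy $d(0,w)\leq1$ and $1/2<d(w,w')\leq1$. By Lemma~\ref{lem rescale}, their norms are bounded. So the triple $c^{-1}(w,w',\infty)$ lies in a fixed compact set of triples of distinct points of $\La$. This triple is the image under $\ga_1^{-1}\ga$ of $c_\ga^{-1}(0,e,\infty)\in\cT$. By proper discontinuity, $\ga_1^{-1}\ga$ belongs to a fixed finite set, which proves the claim.

By Steps~3 and~4, the terms of \eqref{eq series} with $2^{-j-1}<r_\ga\leq2^{-j}$ contribute $O(2^{-j\beta})$. The series converges, and the proposition follows.\qed

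\subsection{The limit set is a real sphere}

\begin{lem}\label{lem linear}
Some model of $\La$ is a real linear subspace of $\bC^n$ of dimension $n$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop key}, there are a model $F$ and a subspace $I=I_a$ such that $\pi_I(\cB(F))$ has positive outer Lebesgue measure. Let $h:\bar I\to F$ be the inverse of $\pi_I$.

Let $z\in\cB(F)$ and $\kappa=\sup_{r\leq1}\kappa(z,r)$. Let $w\in F$ with $0<r:=d(z,w)\leq1$. Lemma~\ref{lem rescale} gives $|w-z|\leq A\kappa r$. Then \eqref{eq proj} gives $|\pi_I(w-z)|\geq r/(2A\kappa)$, so
\[|w-z|\leq2A^2\kappa^2\,|\pi_I(w-z)|\ .\]
Thus $h$ is pointwise Lipschitz at $\pi_Iz$. By Stepanov's theorem \cite[Th.~3.1.9]{Fed}, we may choose $z\in\cB(F)$ so that $h$ is differentiable at $\pi_Iz$. The image $V$ of the derivative is a real subspace of dimension $n$, because $\pi_I\circ h$ is the identity.

As $r\to0$, the graphs $r^{-1}(F-z)$ converge to $V$, uniformly over compact subsets of $\bar I$. On the other hand, by Lemma~\ref{lem rescale}(2), the set $r^{-1}(F-z)$ is the image of a normalized model under a linear similarity of ratio $1$ and distortion at most $\kappa$. It therefore equals $g_r\La\setminus\{\infty\}$, where $g_r$ stays in a compact subset of $G$. If $g$ is a limit of the $g_r$ as $r\to0$, then $\infty\in g\La$ and $g\La\setminus\{\infty\}=V$.
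\end{proof}

\begin{lem}\label{lem real}
The set $\La$ is a $G$-translate of $\bR^n\cup\{\infty\}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem linear}, we may conjugate $\Ga$ so that $\La=V\cup\{\infty\}$, with $V$ a real subspace of dimension $n$. Choose $\ga\in\Ga$ with $x:=\ga^{-1}\infty\neq\infty$, and let $T$ be the translation by $x$, which preserves $V$. The map $p=\ga T\iota$ fixes $\infty$, so it is a similarity, and $\iota(\La)=p^{-1}\La$. Thus $V':=p^{-1}V$ is a model, and it is a real affine subspace. It contains $\iota(\infty)=0$, so it is linear. We have shown that
\[w/q(w)\in V'\qquad\text{for all }w\in V\setminus\{0\}\ .\]

Neither $V$ nor $V'$ contains a complex line. Indeed, $q$ would wind twice around $0$ along a circle in such a line, whereas $q$ does not vanish on the simply connected sets $V\setminus\{0\}$ and $V'\setminus\{0\}$.

Let $v,w\in V$ be linearly independent over $\bR$. They are then independent over $\bC$. The identity
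\[\frac{v+w}{q(v+w)}=\frac{q(v)}{q(v+w)}\cdot\frac{v}{q(v)}+\frac{q(w)}{q(v+w)}\cdot\frac{w}{q(w)}\]
relates three vectors of $V'$. Since $V'\cap iV'=\{0\}$, its two coefficients are real. So $q(v)/q(w)$ is real. As $V\setminus\{0\}$ is connected, $q$ has constant argument on it. Hence $q$ is real and positive definite on $\lambda V$ for some $\lambda\in\bC^*$. An orthonormal basis of $\lambda V$ gives an element of $\OO(n,\bC)$ which sends $\bR^n$ to $\lambda V$.
\end{proof}

\subsection{Proofs of the Main Theorem and of the corollaries}

\begin{proof}[Proof of the Main Theorem]
We may assume that $\Ga$ is not virtually cyclic. By Selberg's lemma, Theorem~\ref{theo BM} and Lemma~\ref{lem graph},
\[\vcd(\Ga)=\dim\La+1\leq n+1=2k-1\ .\]
Suppose that equality holds. Lemma~\ref{lem real}, applied to a subgroup of finite index, allows us to conjugate $\Ga$ so that $\La=\bR^n\cup\{\infty\}$. Then $\Ga$ is a discrete subgroup of the stabilizer $\PO(2k-1,1)$ of this sphere. It acts cocompactly on triples of distinct points of the sphere, and $\PO(2k-1,1)$ acts properly and transitively on them. So $\Ga$ is a uniform lattice.

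Conversely, a uniform lattice of $\PO(2k-1,1)$ has $\vcd$ equal to $2k-1$. It is $P_1$-Anosov, because its elements have second singular value $1$ and it is quasi-isometrically embedded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro S7}]
After passing to a subgroup of finite index, the group $\Ga$ is torsion-free and lies in $\SO(8,\bC)$, so it embeds in $\PSO(8,\bC)$. By Theorem~\ref{theo KT}, it has cohomological dimension $7$ and is Anosov with respect to $\alpha_3$ or $\alpha_4$. A triality automorphism $\psi$ of $\PSO(8,\bC)$ sends this root to $\alpha_1$. Then $\psi(\Ga)$ is $P_1$-Anosov. By the Main Theorem with $k=4$, it is a uniform lattice in a conjugate of $\PO(7,1)$.

Triality exchanges the standard representation with a half-spin representation. So $\Ga$ is virtually a uniform lattice in a half-spin copy $L$ of $\Spin(7,1)$. The action of $L$ on $\bS^7_\bC$ is proper, since that of a uniform lattice of $L$ is. The quotient is therefore standard.
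\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro G2}]
The spin representation embeds $\Spin(7,\bC)$ in $\SO(8,\bC)$ and identifies $\Spin(7,\bC)/\Gt(\bC)$ with $\bS^7_\bC$. By Corollary~\ref{coro S7}, a group $\Ga<\Spin(7,\bC)$ defining a compact quotient is virtually a lattice in a real form $L$ of $\SO(8,\bC)$ with no compact factor. By the Borel density theorem, $\Ga$ is Zariski dense in the complex algebraic group $\SO(8,\bC)$. This contradicts $\Ga<\Spin(7,\bC)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro dod}]
If $\La$ is finite, then $\Omega_\Ga$ is nonempty and $\Ga$ is not a lattice. Otherwise, assume $\infty\in\La$ and let $E=\La\setminus\{\infty\}$. The maximal isotropic subspaces of $\bC^{2k}$ which do not contain $\infty$ meet the chart $\bC^n$ exactly in the affine subspaces $z+I$, with $I\subset\bC^n$ maximal isotropic. So $\Omega_\Ga$ is empty if and only if $\pi_I(E)=\bar I$ for every $I$. By Lemma~\ref{lem graph}, this means that $\dim\La=n$, and the Main Theorem applies.
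\end{proof}

\end{document}
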